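\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2.8cm]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textnormal{(\roman*)},leftmargin=9mm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\T}{\mathbb T}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fU}{\mathfrak U}
\newcommand{\db}{\bar\partial}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\GV}{\mathrm{GV}}
\DeclareMathOperator{\Chow}{Chow}
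\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Real}{Re}
\newcommand{\RcHom}{R\mathcal Hom}
\newcommand{\ExpChow}{\operatorname{Exp}_{\mathrm{Chow}}}

\title[Hilbert schemes of curves and the Macdonald formula]
{Hilbert Schemes of Curves and the Macdonald Formula on Calabi--Yau Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every smooth quasi-projective Calabi--Yau threefold we construct
orientations and compute the vanishing-cycle direct images from the Hilbert
schemes of curves to the Chow varieties. Up to the contribution of points,
they are the Chow exponential of the Gopakumar--Vafa complexes. The
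stable-pair direct images are the exponential itself. Both isomorphisms are
global and hold in the derived category, without semisimplification. They
give the cohomological DT/PT correspondence and a product formula for Betti
numbers. Although the vanishing-cycle sheaves need not be pure, all these
direct images split into their perverse cohomology sheaves, and relative
hard Lefschetz holds for stable pairs and stable sheaves.
\end{abstract}

\maketitle

\section{Introduction}

Gopakumar and Vafa predicted that the curve counts of a Calabi--Yau
threefold are determined by the cohomology of moduli spaces of
one-dimensional sheaves \cite{GV}. The counts can be defined with Hilbert
schemes of curves \cite{MNOP} or with stable pairs \cite{PT}. After work of
Hosono--Saito--Takahashi and Kiem--Li \cite{HST,KL}, Maulik--Toda defined the
sheaf side by pushing a vanishing-cycle sheaf to the Chow variety and taking
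perverse cohomology \cite{MT}. Choi--Katz--Klemm proposed a refined product
formula for stable pairs \cite{CKK}.

For one smooth curve the prediction is Macdonald's formula. Maulik--Yun,
Migliorini--Shende and Migliorini--Shende--Viviani extended it to families
of reduced planar curves \cite{MY,MiS,MSV}. Using the symmetric algebra of
Nekrasov--Okounkov \cite{NO}, Zhao stated it as an identity of semisimplified
complexes on the Chow varieties of a local del Pezzo surface \cite{Zhao1}.
Theorem~1.1 of that paper is conditional. Given compatible orientations and
the identity over reduced cycles, it shows that the full identity is
equivalent to the absence of nonreduced supports. In subsequent work on local
del Pezzo surfaces he proved the semisimplified identity, in particular for
the plane and the quadric \cite{Zhao2}. The comparison of Hilbert schemes
with stable pairs has been carried out for numerical invariants
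\cite{Bridgeland,Toda1} and for motivic invariants \cite{Chang}.

This paper treats every Calabi--Yau threefold, both moduli spaces, and the
complexes themselves. The last point matters because vanishing-cycle sheaves
need not be pure. Neither a semisimplified identity nor an identity that is
only local on the Chow variety determines the Betti numbers.

Let $X$ be a smooth quasi-projective complex threefold with a nowhere
vanishing algebraic $3$-form $\Omega$. All sheaves and cycles on $X$ have
compact support. Let $\Chow_\beta$ be the variety of effective one-cycles of
class $\beta$. Let $I_{\chi,\beta}$ and $P_{\chi,\beta}$ be the Hilbert
scheme and the stable-pair space of class $\beta$ and Euler characteristic
$\chi$. Let $M_\beta$ be the space of stable sheaves of class $\beta$ with
$\chi=1$. Once oriented, each carries a perverse sheaf $\Phi$ of vanishing
cycles. Denote the direct images on $\Chow_\beta$ by $K^\DT_{\chi,\beta}$,
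$K^\PT_{\chi,\beta}$ and $K^\GV_\beta$. Put
\begin{equation}\label{eq:A}
 \mathcal P_{\beta,i}={}^pH^iK^\GV_\beta,\qquad
 \mathcal A_\beta(q)=\bigoplus_{i\in\Z}\ \bigoplus_{u,v\ge0}
 q^{\,i+1+u+v}\,\mathcal P_{\beta,i}[-i-1-2v].
\end{equation}
For local $\Pp^2$ this is the connected Macdonald complex of \cite{Zhao1}.
If $\mu_n$ is addition of $n$ cycles, set
$\ExpChow(A)=\bigoplus_n(R\mu_{n*}A^{\boxtimes n})^{\mathfrak S_n}$, with
Koszul signs and with the formal variables $q,Q$ even. Finally put
\[
 \mathcal Z_\bullet=\bigoplus_{\chi,\beta}
 q^\chi Q^\beta K^\bullet_{\chi,\beta}[-\chi]\quad(\bullet=\DT,\PT),
 \qquad
 \mathcal Z_0=\bigoplus_{n\ge0}q^nH^*(\Hilb^nX,\Phi)[-n].
\]

\begin{theorem}[The Chow exponential]\label{thm:main}
For every $X$, the stack of sheaves of dimension at most one has an
orientation such that, for the induced orientations of the three moduli
spaces,
\[
 \mathcal Z_\DT\cong\mathcal Z_0\otimes
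 \ExpChow\Bigl(\bigoplus_{\beta>0}\mathcal A_\beta(q)Q^\beta\Bigr),
 \qquad
 \mathcal Z_\PT\cong
 \ExpChow\Bigl(\bigoplus_{\beta>0}\mathcal A_\beta(q)Q^\beta\Bigr).
\]
Each coefficient is an isomorphism in $D^b_c(\Chow_\beta,\Q)$.
\end{theorem}

\begin{proof}
The orientation is given by Proposition~\ref{prop:orientation}. The second
formula is Theorem~\ref{thm:PT}. The first follows from it and
Theorem~\ref{thm:DTPT}.
\end{proof}

Embed $X$ in a projective space and put $H=\Ocal_X(3)$. On $P_{\chi,\beta}$
and $M_\beta$ let $\mathcal L_k=\det R\Gamma(F\otimes H^{-k})^{-1}$. On
$M_\beta$ we normalize the universal sheaf $F$ by $\det R\Gamma(F)\cong\Ocal$.

\begin{theorem}[Decomposition and supports]\label{thm:decomp}
For these orientations the following hold.
\begin{enumerate}
\item For $K=K^\PT_{\chi,\beta}$ or $K^\GV_\beta$ and $k\gg0$, the maps
$c_1(\mathcal L_k)^i:{}^pH^{-i}K\to{}^pH^iK$ are isomorphisms.
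\item Each of $K^\DT_{\chi,\beta}$, $K^\PT_{\chi,\beta}$ and $K^\GV_\beta$ is
the direct sum of its shifted perverse cohomology sheaves.
\item The support of a simple perverse constituent of $K^\DT_{\chi,\beta}$ or
$K^\PT_{\chi,\beta}$ has the form $\mu_n(Z_1\times\dots\times Z_n)$, where
each $Z_j$ is the support of a simple constituent of some
$\mathcal P_{\beta_j,i}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Parts (i) and (ii) are contained in Theorems~\ref{thm:PT}
and~\ref{thm:DTPT}. Part (iii) follows from Theorem~\ref{thm:main}, because a
finite map sends an intersection complex to an intersection complex on the
image of its support.
\end{proof}

\begin{corollary}[Refined product]\label{cor:betti}
Put $b_{\beta,i,k}=\dim\mathbb H^k(\Chow_\beta,\mathcal P_{\beta,i})$. Then
\[
 \sum_{\chi,\beta,k}\dim H^k(P_{\chi,\beta},\Phi)\,(-y)^k(-q)^\chi Q^\beta
 =\prod_{\beta,i,k}\ \prod_{u,v\ge0}
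 \bigl(1-q^{\,i+1+u+v}y^{\,k+v-u}Q^\beta\bigr)^{(-1)^{i+k}b_{\beta,i,k}}.
\]
The same series for $I_{\chi,\beta}$, divided by its $\beta=0$ part, equals
the same product.
\end{corollary}

\begin{proof}
Hypercohomology sends $\ExpChow$ to the graded symmetric algebra. Take the
Poincar\'e series in $-y$ and replace $qy$ by $q$.
\end{proof}

The proof projects a neighbourhood of a curve in $X$ to $\Pp^2$. The volume
form embeds this neighbourhood in an affine bundle modelled on $K_{\Pp^2}$.
The direct images for $X$ then become vanishing cycles of those for the local
plane, with respect to an Abel--Jacobi function. We show that the resulting
local isomorphisms do not depend on the projection, so they glue. Hilbert
schemes are reached by a wall-crossing that splits in the derived category.

Several ideas come from earlier work. The Abel--Jacobi and Chern--Simons
potentials appear in \cite{DT}. Transporting a decomposition by the vanishing
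cycles of a function on the base is the method of \cite{MT,MS1,KK}.
Kinjo--Masuda described sheaves on an algebraic torsor under a canonical
bundle as a critical locus \cite{KM}, and our chart is a form of the ADHM
description \cite{Diaconescu}. Lemma~\ref{lem:deform} is related to deformed
dimensional reduction \cite{DP}. Orientations on Calabi--Yau threefolds were
constructed by Joyce--Upmeier \cite{JU}; we construct ours directly because we
need their local form. The wall in Section~\ref{sec:hilbert} is that of
\cite{Bridgeland,ST,Toda1}, and its splitting adapts the Euler class argument
of Atiyah--Bott \cite{AB}.

The two main results used without proof are the semisimplified identity for
the local plane (Theorem~\ref{thm:zhao}) and hyperbolic localization for
$\Phi$ (Theorem~\ref{thm:KPS}). As in \cite{Zhao1}, we work with rational
constructible complexes. We do not claim a lift to Hodge modules, and we do
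not evaluate $\mathcal Z_0$.

Sections~\ref{sec:vc} and~\ref{sec:plane} contain the facts on vanishing
cycles and on the local plane. Section~\ref{sec:affine} builds the local
models and Section~\ref{sec:or} the orientation. Sections~\ref{sec:PT}
and~\ref{sec:hilbert} treat stable pairs and Hilbert schemes.

\section{Vanishing cycles on sheaves and pairs}\label{sec:vc}

For a holomorphic function $f$ put
$\phi_fK=(R\Gamma_{\{\Real f\ge0\}}K)|_{\{\Real f=0\}}$, and use the same
notation for real functions. We shrink the domain so that zero is the only
critical value. On constructible complexes $\phi_f$ is then the perverse exact
vanishing-cycle functor \cite{KS}. It commutes with proper direct image. The
Thom--Sebastiani isomorphism \cite{Massey} is induced by an inclusion of
supports, so it commutes with permutations of the factors.

We use $d$-critical structures and orientations as in \cite{Joyce}, and the
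sheaf $\Phi$ of \cite{BBDJS,BBBJ}. A critical chart $(U,g)$ has its own
orientation $K_U$, for which $\Phi=\phi_g\Q_U[\dim U]$. Multiplying the
$d$-critical section by a nonzero constant does not change the isomorphism
class of $\Phi$.

\subsection{The \texorpdfstring{$d$}{d}-critical section}

Let $\fM$ be the stack of sheaves on $X$ of dimension at most one. It is the
truncation of a $(-1)$-shifted symplectic stack, with form
$\int_X\Omega\wedge\mathrm{ch}_2$ \cite{PTVV,BD}. It therefore has a
$d$-critical section $s$, with canonical bundle $K_\fM=\det\RHom(F,F)$
\cite{BBBJ}.

We recall the standard Dolbeault description of $s$; compare
\cite[Appendix~A]{Toda2}. Represent $F$ near its support by a graded bundle
with a flat Dolbeault superconnection $\nabla_0$. Let $\mathfrak g$ be the dg
algebra of compactly supported $(0,*)$-forms with values in its endomorphisms.
Let $(R,\mathfrak m)$ be a power series ring, with differential $\delta$. A
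deformation of $F$ over $R/J$ is represented by $\nabla=\nabla_0+a$, where
$a\in\mathfrak g^1\widehat\otimes\mathfrak m$ and $\nabla^2\equiv0$ modulo
$J$. The pullback of $s$ is the class in $R/J^2$ of the Chern--Simons
function, which is determined by
\begin{equation}\label{eq:CS}
 \mathrm{CS}(0)=0,\qquad
 \delta\,\mathrm{CS}=\int\Omega\wedge\str(\delta\nabla\cdot\nabla^2).
\end{equation}
Indeed, compute $\mathrm{ch}_2$ on the Maurer--Cartan stack of $\mathfrak g$
with the connection that is trivial in the moduli directions. The shifted
form is then the constant form
$\frac12\int\Omega\wedge\str(\delta a\,\delta a)$. This is a Darboux chart
with Hamiltonian $\mathrm{CS}$. In particular $s$ depends only on an analytic
neighbourhood of the support.

\subsection{Pairs}

Let $\fW$ be the stack of pairs $\sigma:\Ocal_X\to F$ with $F\in\fM$ and with
zero-dimensional cokernel. It contains $I_{\chi,\beta}$ and $P_{\chi,\beta}$
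as open substacks. We give it the pullback of $s$. Up to sign this is the
usual structure on these spaces: the superconnection of $[\Ocal_X\to F]$ is
triangular with constant first entry, so its Chern--Simons function is minus
that of $F$.

\begin{lemma}\label{lem:pairs}
Let $(U,g)$ be a critical chart of a smooth atlas of $\fM$. Let
$\partial:A^0\to A^1$ be a map of vector bundles on $U$ that represents
$R\Gamma(F)$ on $\Crit(g)$. Near the points of $\fW$, the space
$U'=\{(u,a):\partial_ua=0\}$ is smooth and $(U',g)$ is a critical chart for
$\fW$. Moreover $K_\fW\cong K_\fM\otimes\det R\Gamma(F)^{-2}$. Thus an
orientation of $\fM$ induces one of $\fW$, and the orientation of $U$ induces
that of $U'$.
\end{lemma}

\begin{proof}
Let $C$ be the scheme-theoretic support of $F$. The cokernel of $\sigma$ is
finite, so $H^1(\Ocal_C)\to H^1(F)$ is onto. This map is the composite of
$\eta\mapsto\eta\cdot\mathrm{id}\in\Ext^1(F,F)$ with the derivative of the
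equation of $U'$. Hence $U'$ is smooth, and the image of $TU'$ spans $TU$
together with the directions $\eta\cdot\mathrm{id}$.

Let $J$ be the Jacobian ideal of $g$, and let $v$ be a vector field whose value
at the given point is such a direction. Since $C$ has a neighbourhood covered
by two Stein open sets, $\eta$ extends to a $\db$-closed form near $C$. By
\eqref{eq:CS}, modulo $\mathfrak mJ$,
\[
 v(g)=\int\Omega\wedge\eta\wedge\str\nabla^2
 =\int\Omega\wedge\eta\wedge\db\str a=0.
\]
By Nakayama's lemma the derivatives of $g|_{U'}$ generate $J\Ocal_{U'}$, which
is the ideal of $\fW$.

Finally, $TU'/T\Crit(g|_{U'})\to TU/T\Crit(g)$ is an isometry for the Hessians.
So the isomorphism of canonical bundles given by the two charts is, at each
point, the one induced by the exact sequence of Zariski tangent spaces. It is
therefore independent of the chart.
\end{proof}

\subsection{Deforming a potential of weight one}

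\begin{lemma}\label{lem:deform}
Let $\pi:U\to B$ be a holomorphic map of complex manifolds and $W$ a
holomorphic function on $U$. Suppose that $\Crit(W)$ is proper over $B$, and
that $\mathbf eW=W$ for a vector field $\mathbf e$ with $d\pi(\mathbf e)=0$.
Let $f$ be holomorphic near $b_0\in B$. After shrinking $B$, there are
arbitrarily small closed neighbourhoods $Y$ of $\Crit(W)$, proper over $B$,
such that for all small $t>0$ the maps
\begin{equation}\label{eq:zigzag}
 \Q_Y\longleftarrow R\Gamma_{\{\Real W\ge0\}}\Q_Y\longrightarrow\phi_W\Q_Y
\end{equation}
become isomorphisms under $R\pi_*\phi_{W+tf}$. The images of the three terms
under $\phi_{W+tf}$ are supported in the interior of $Y$, on
$\bigcup_{0\le t'\le t}\Crit(W+t'f)$. In particular
\[
 R\pi_*\phi_{W+tf}\Q_Y\cong\phi_fR\pi_*\phi_W\Q_U .
\]
\end{lemma}

\begin{proof}
Put $w=\Real W$. Choose a smooth function $r\ge0$ with zero set $\Crit(W)$
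whose small sublevel sets are proper over $B$. Let $Y=\{r\le\epsilon\}$, where
$\epsilon$ is a regular value of $r$ both on $U$ and on the manifold
$\{w=0\}\setminus\Crit(W)$. Then $dw|_{\partial Y}\ne0$ where $w=0$. Put
$E=R(\pi,w)_*\Q_Y$, a complex on $B\times\mathbb R$.

Suppose $(\eta,\tau)$ lies in the singular support of $E$. By
\cite[Proposition~5.4.4]{KS}, the form $\pi^*\eta+\tau\,dw$ either vanishes at
a point of $Y$ or is conormal to $\partial Y$. In the first case, pairing with
$\mathbf e$ gives $\tau w=0$. In the second, compactness gives
$|\tau|\le c|\eta|$ for a constant $c$, provided $|w|$ is small. Thus
$|\tau|\le c|\eta|$ whenever $w$ is small and nonzero.

Let $j_\pm$ be the inclusions of $\{\pm w>0\}$. Up to shift, the cones of the
direct images of the two maps \eqref{eq:zigzag} are $Rj_{-*}j_-^*E$ and
$j_{+!}j_+^*E$. By \cite[Theorem~6.3.1]{KS}, the singular support of each
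consists of limits of covectors $(\eta,\tau-\lambda)$, with $\lambda\ge0$ and
$(\eta,\tau)$ in the singular support of $E$ over $\{w\ne0\}$. It is therefore
contained in $\{\tau\le c|\eta|\}$ near $w=0$. For small $t$ the covector
$(t\,d\Real f,1)$ is not in this set. Hence $\phi_{w+t\Real f}$ kills both
cones, and proper base change gives the first assertion.

Away from $\Crit(W)$ the third term of \eqref{eq:zigzag} is zero. The second is
$\Q_{Y\cap\{w>0\}}$, whose singular support is generated by $-dw$ and the
conormal of $\partial Y$. This gives the assertion on supports. Since
$\phi_W\Q_U$ is supported on $W=0$, the functors $\phi_{W+tf}$ and $\phi_f$
agree on it.
\end{proof}

\section{The local plane}\label{sec:plane}

Put $\omega=K_{\Pp^2}$. A superscript $0$ refers to the threefold
$\Tot(\omega)$, with the orientation of its shifted cotangent description.
The space $M^0_d$ is the smooth moduli space of stable sheaves on $\Pp^2$, and
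its sheaf $\Phi$ is the shifted constant sheaf. Let $g_d$ be the genus of a
smooth plane curve of degree $d$, and $V_d$ the local system of first
cohomology groups of these curves.

\begin{theorem}[Maulik--Shen; Zhao]\label{thm:zhao}\leavevmode
\begin{enumerate}
\item $\mathcal P^0_{d,i}=\IC(\wedge^{g_d+i}V_d)$ \cite[Theorem~0.4]{MS2}.
\item After each coefficient $K$ is replaced by
$\bigoplus_i({}^pH^iK)^{\mathrm{ss}}[-i]$, the series $\mathcal Z^0_\PT$ is
isomorphic to $\ExpChow(\bigoplus_d\mathcal A^0_d(q)Q^d)$ \cite{Zhao2}.
\item The support of each simple perverse constituent of $K^{0,\PT}_{\chi,d}$
meets the locus of reduced curves. Over this locus $P^0_{\chi,d}$ is a smooth
relative Hilbert scheme and $\Phi$ is the shifted constant sheaf \cite{Zhao2}.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:pure}
The complexes $K^{0,\PT}_{\chi,d}$ are semisimple, so
Theorem~\ref{thm:zhao}\textup{(ii)} holds without semisimplification.
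Theorem~\ref{thm:decomp}\textup{(i)} holds for the local plane.
\end{proposition}

\begin{proof}
Lift $\Phi$ to a self-dual monodromic mixed Hodge module \cite{BBDJS}. Since
$P^0_{\chi,d}$ is projective, the direct image is self-dual. It suffices to
show that it has weights $\le0$, for then it is pure and hence semisimple
\cite{Saito}. Scaling the fibres of $\omega$ gives a $\C^*$-action over the
Chow variety, and $s$ has weight one. Stratify $P^0_{\chi,d}$ by attracting
sets, with limit maps $\eta$. It is enough to bound the weights of $\eta_!$ of
the restriction of $\Phi$ to each stratum. This is local on the fixed locus.
By \cite[Proposition~2.43]{Joyce} we may work in an affine equivariant chart
$(U,W)$, with $W$ of weight one.

Let $U^+$ and $U^-$ be the attracting and repelling sets of $U$, and put
$h(A)=\eta_!(A|_{U^+})$. For weakly equivariant $A$, Braden's theorem computes
$h(A)$ from the exceptional restriction to $U^-$ \cite{Braden}. Note that
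$W=0$ on $U^-$. Let $j$ and $i$ be the inclusions of $\{W\ne0\}$ and
$\{W=0\}$. Take for $A$ the constant sheaf on $U\setminus U^+$, extended by
zero. Put $A_L=j^*A\otimes W^*L$, where $L$ is a complex local system of rank
one on $\C^*$. Then $h(Rj_*A_L)=0$ by Braden's theorem, and $h(j_!A_L)=0$ by
definition. Hence $h(i^*Rj_*A_L)=0$ for every $L$. This says that the
monodromy on $h$ of the nearby cycles of $A$ has no eigenvalue, so that
complex is zero. Also $h(i^*A)=0$. Therefore $h(\phi_WA)=0$, and
\[
 h(\phi_W\Q_U)\cong\eta_!\phi_W\Q_{U^+}.
\]
The map $\eta$ on $U^+$ is an affine bundle with positive weights, so $W$ is
linear on its fibres. By dimensional reduction \cite[Theorem~A.1]{Davison},
the right side is $\eta_!$ of the constant sheaf on the union of the fibres on
which $W=0$. It has weights $\le0$, as required.

By Theorem~\ref{thm:zhao}(iii), the Lefschetz maps for pairs are isomorphisms
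if they are so over reduced curves. There the pair of $Z\subset C$ has
cokernel $\mathcal Ext^1_C(\Ocal_Z,\Ocal_C)$. By Serre duality $\mathcal L_k$
is $\det H^0(\Ocal_Z(k+d-3))$, up to a line bundle from the base. It is
relatively ample for $k\gg0$, and relative hard Lefschetz applies. For sheaves
it suffices, by Theorem~\ref{thm:zhao}(i), to check over smooth curves. On
their Jacobians $c_1(\mathcal L_k)$ is $kd$ times the theta class.
\end{proof}

\section{Affine bundles over the plane}\label{sec:affine}

\subsection{Presentations}

Let $\mathcal N$ be the space of triples $\nu=(\nu_0,\nu_1,\nu_2)$ of cubic
forms on the ambient projective space of $X$. A triple defines a rational map
$p=p_\nu$ to $\Pp^2$ with $p^*\Ocal(1)=H$. Write
$S=\Pp^2\setminus\{[0:0:1]\}=\Tot(\Ocal_{\Pp^1}(1))$, with base coordinate $z$
and fibre coordinate $\zeta$.

\begin{definition}
Let $C\subset X$ be a compact algebraic subset of dimension at most one. A
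\emph{double pair} is a pair $x\ne x'$ in $C$ with $p(x)=p(x')$. The triple
$\nu$ is \emph{adapted} to $C$ if $p$ is defined and submersive along $C$ and
has finitely many double pairs. A \emph{presentation} along $C$ consists of an
adapted $\nu$ and a $C^\infty$ section $y$ of $p^*\omega$ near $C$, regarded as
a $2$-form, such that
\[
 dy=\Omega+p^*\alpha
\]
for a $(2,1)$-form $\alpha$ on a neighbourhood $V$ of $p(C)$, and such that
$y(x)\ne y(x')$ for every double pair. It is \emph{special} if $p(C)\subset S$
and $\alpha=0$ near $z=\infty$.
\end{definition}

In a \emph{family} of presentations over a complex manifold $\Lambda$, we
require that $\nu$ and $\alpha$ be holomorphic in $\lambda\in\Lambda$, and
that $\db y=p^*\alpha$ hold near $C\times\Lambda$ in $X\times\Lambda$.

Let $p:X_\alpha\to V$ be the $\omega$-torsor with Dolbeault class $\alpha$. It
is the smooth manifold $\Tot(\omega|_V)$, with tautological section $y$, on
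which $y+p^*\eta$ is a holomorphic fibre coordinate whenever
$\db\eta=-\alpha$. Its volume form is $dy-p^*\alpha$.

\begin{lemma}\label{lem:present}\leavevmode
\begin{enumerate}
\item A presentation embeds a neighbourhood $X'$ of $C$ as an open subset of
$X_\alpha$, preserving volume forms. A compact curve in $X_\alpha$ has
finitely many double pairs. Hence $(\nu,y)$ is a presentation along every
compact algebraic subset of $X'$ of dimension at most one.
\item The adapted triples form a nonempty Zariski open set
$\mathcal N_C\subset\mathcal N$. Families of presentations exist locally on
$\mathcal N_C$. For fixed $\nu$, the possible $y$ form the complement of
finitely many hyperplanes in a complex affine space. The same statements hold
for special presentations.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map $(p,y)$ preserves the volume forms, so it is a local
biholomorphism. It is injective on $C$, hence near $C$. For a compact curve
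$C'\subset X_\alpha$, the difference $y(x)-y(x')$ is a holomorphic section of
the pullback of $\omega$ to $C'\times_VC'$. Since $\omega$ is negative, it
vanishes on every one-dimensional component.

(ii) A general triple is adapted, by a dimension count. Fix an adapted triple.
Cover $p(C)$ by small open sets $V_j$ whose overlaps stay away from the
singular points of $p(C)$, the images of double pairs, and the points with
$z=\infty$. Near $C\cap p^{-1}(V_j)$, integration along the fibres of $p$ gives
a holomorphic section $y_j$ with $dy_j=\Omega$. Over an overlap $p$ embeds
$C$, so $y_j-y_k$ is pulled back from $\Pp^2$. For a partition of unity
$\rho_j$, the section $y=\sum p^*\rho_j\,y_j$ then has $dy-\Omega$ pulled back
from $\Pp^2$. The constants of integration at the points of double pairs are
arbitrary, so we can separate these points. The construction extends to a
family over nearby $\nu$, and it is special when $p(C)\subset S$.

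By (i), the constructible set $\mathcal N_C$ is open. The condition on $dy$ is
affine linear in $y$, and each double pair removes a hyperplane.
\end{proof}

For a sheaf $F$ on $X_\alpha$ write $G=p_*F$. There is an exact sequence
\begin{equation}\label{eq:res}
 0\longrightarrow p^*(G\otimes\omega^{-1})\xrightarrow{\ y-\varphi\ }p^*G
 \longrightarrow F\longrightarrow0,
\end{equation}
where, in any local holomorphic fibre coordinate $y$, the endomorphism
$\varphi$ is the action of $y$ on $G$.

\subsection{The critical chart}

Fix $\gamma\in\Chow_\beta$, a special presentation along its support $C$, and
an integer $m>0$. Put $d=H\cdot\beta$ and $b_0=p_*\gamma$. The curves of
degree $d$ in $S$ are parametrized by the first of the spaces
\[
 B=\bigoplus_{i=1}^dH^0(\Pp^1,\Ocal(i))\ \subset\
 B^+=\bigoplus_{i=1}^dH^0(\Pp^1,\Ocal(i)(im\infty)).
\]
Let $\fU$ be the smooth stack of triples $(E,\theta,\xi)$, where $E$ is a
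bundle of rank $d$ on $\Pp^1$ with $H^1(\End E(1)(m\infty))=0$, and
\[
 \theta\in H^0(\End E(1)(m\infty)),\qquad
 \xi\in H^0\bigl(\End E\otimes K_{\Pp^1}(-1)|_{m\infty}\bigr).
\]
The characteristic polynomial of $\theta$ gives a map $\fU\to B^+$.

Choose a small disc $\Delta$ about $\infty$ such that $\alpha=0$ over a
neighbourhood of $\overline\Delta$ and $p(C)$ is unramified over
$\partial\Delta$. Over $\Pp^1\setminus\Delta$ the curve has a Stein
neighbourhood, on which $\alpha=-\db\eta$. Over $\partial\Delta$ the form
$\eta$ is holomorphic, and we write $\eta=h_\zeta\,dz\wedge d\zeta$ for a
function $h(z,\zeta)$. Put
\[
 W=\oint_{\partial\Delta}\tr(\xi\theta)\,dz,\qquad
 f=\oint_{\partial\Delta}\tr h(z,\theta)\,dz+\text{const},\qquad f(b_0)=0 .
\]
Here $h(z,\theta)$ is defined by functional calculus, and $f$ is a holomorphic
function near $b_0$ in $B^+$. By Stokes' theorem, $\pm f(b)$ is the integral
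of $\alpha$ over the chain swept out by the spectral curves from $b_0$ to $b$.
So $f$ depends only on the presentation, and it is additive under addition of
cycles. It vanishes on images of cycles near $\gamma$, since $dy-\Omega$
integrates to zero over a family of curves in $X$.

\begin{proposition}\label{prop:chart}
Over a neighbourhood of $b_0$, the critical locus of $W+f$ is the stack of
those pure sheaves on $X_\alpha$ whose direct image $E$ on $\Pp^1$ satisfies
the vanishing above. The function $W+f$ represents $s$, up to a universal
nonzero factor.
\end{proposition}

\begin{proof}
A pure sheaf on $X_\alpha$ is a bundle $E$ with a regular Higgs field $\theta$
and two fields $\varphi_\infty$ on $\Delta$ and $\varphi_{\mathrm{out}}$
outside it. These commute with $\theta$ and satisfy
$\varphi_{\mathrm{out}}=\varphi_\infty+h_\zeta(z,\theta)$ on $\partial\Delta$.

We differentiate $W+f$ over an arbitrary Artinian base. The derivative in
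$\xi$ says that $\theta$ is regular. The derivative in $\theta$ is the
\v Cech class of $\xi+h_\zeta(z,\theta)$ in
$H^1(\End E\otimes K_{\Pp^1}(-1)(-m\infty))$. It vanishes exactly when there
are fields $\varphi_\infty,\varphi_{\mathrm{out}}$ with the required jump and
with $\varphi_\infty|_{m\infty}=\xi$. They are unique, since the corresponding
$H^0$ is zero. Their commutators with $\theta$ glue to a section
$[\theta,\varphi]$ of $\End E\otimes K_{\Pp^1}$. The derivative along a
\v Cech deformation $\upsilon$ of $E$ is then
$\pm\oint\tr(\upsilon[\theta,\varphi])$. By Serre duality it vanishes for all
$\upsilon$ exactly when $[\theta,\varphi]=0$. This proves the first assertion.

Let $R$ be the completed local ring of an atlas of $\fU$ at a critical point
$F$, and let $J$ be the Jacobian ideal. We compute \eqref{eq:CS} in $R/J^2$ by
integrating first in $y$ and then in $\zeta$.

\emph{Integration in $y$.} Let $D$ be a Dolbeault superconnection on $V$
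representing $G$. By \eqref{eq:res}, $F$ is the cone of $u_0=y-\varphi_0$,
where $\varphi_0$ has total degree zero and $[D,\varphi_0]=\alpha$. The
universal deformation is the cone of $u=y-\varphi$ for a differential
$D_1=D+b$. Here $b$ and $\varphi-\varphi_0$ have compact support in $V$, and
both $D_1^2$ and $\epsilon=[D_1,u]=\alpha-[D_1,\varphi]$ vanish modulo $J$. We
claim that
\begin{equation}\label{eq:BF}
 \mathrm{CS}\equiv\pm2\pi i\int_V\str(\varphi D_1^2+\alpha b)\pmod{J^2}.
\end{equation}
Choose $r$ so large that $u_0$ is invertible for $|y|\ge r/2$. Let $\rho$ be a
cutoff equal to $1$ for $|y|\le r/2$ and to $0$ for $|y|\ge r$. Put
\begin{equation}\label{eq:cutoff}
 e=(1-\rho)u^{-1}\epsilon,\qquad D_2=D_1+e,\qquad
 \mathsf g=\rho+(1-\rho)u_0^{-1}u .
\end{equation}
Let $\nabla$ be the cone of $u\mathsf g^{-1}$, from $\mathsf gD_2\mathsf g^{-1}$
to $D_1$. Modulo $J$ it is isomorphic to the universal deformation. For
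$|y|\ge r$ it is the cone of $u_0$ from $u_0^{-1}D_1u_0$ to $D_1$, so
$\nabla-\nabla_0$ commutes with the contracting homotopy $u_0^{-1}$.

Enlarge $\mathfrak g$ by allowing all forms, supported over a compact subset of
$V$, that commute with this homotopy for large $|y|$. The quotient by
$\mathfrak g$ is acyclic and the supertrace vanishes on it. Hence
\eqref{eq:CS} may be computed with $\nabla$, and the integrand vanishes for
$|y|\ge r$. Since $\nabla$ is triangular, expansion gives
\[
 \str(\delta\nabla\,\nabla^2)
 =-\delta\str\bigl(eD_1^2+\tfrac12e[D_1,e]+\tfrac13e^3\bigr)
 +\db\str\bigl(\mathsf g^{-1}\delta\mathsf g\,D_2^2-e\,\delta b
 -\tfrac12e\,\delta e\bigr).
\]
The first bracket lies in $J^2$. On $|y|=r$ the second supertrace is
\[
 -\str(\delta\varphi\,u^{-1}D_1^2+u^{-1}\epsilon\,\delta b)+O(y^{-2}).
\]
Its residue in $y$ is $-\str(\delta\varphi\,D_1^2+\epsilon\,\delta b)$, whose
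integral over $V$ is $-\delta\int_V\str(\varphi D_1^2+\alpha b)$. Stokes'
theorem proves \eqref{eq:BF}.

\emph{Integration in $\zeta$.} Cut off the polar part of $\theta$ to obtain a
smooth field $\tilde\theta$ that equals $\theta$ modulo $J$ and outside
$\Delta$. Represent the deformation of $G$ by the cone of
$v=\zeta-\tilde\theta$, with value $v_0$ at the closed point. Modify this cone
as in \eqref{eq:cutoff}, with $v$ in place of $u$ and with a cutoff $\rho$ in
$V$ equal to $1$ near the curve. Away from the curve the result is flat and
contractible, and a unipotent gauge transformation makes $b$ compactly
supported.

Over $\Delta$ we have $\alpha=0$, and modulo $J^2$
\[
 \str(\varphi D_1^2)=\pm\db\rho\wedge\tr(\varphi_\infty v^{-1}\db\tilde\theta).
\]
Its integral is $\pm2\pi i\oint\tr(\varphi_\infty\theta)\,dz\equiv\pm2\pi iW$.
Outside $\Delta$ we have $D_1^2=0$ and $\str b=\pm\db\log\det\mathsf g$, where
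$\det\mathsf g$ is $1$ near the curve and $\det v/\det v_0$ far from it.
Substituting $\alpha=-\db\eta$ and applying Stokes' theorem twice gives
\[
 \int_V\alpha\str b
 =\pm\oint\!\!\oint h_\zeta\log\frac{\det v}{\det v_0}\,d\zeta\,dz=\pm2\pi if .
\]
The signs are universal. The last two agree, because $\mathrm{CS}$ is critical
along $V(J)$, whereas $W-f$ is not when $d=1$ and $h$ is a suitable function
linear in $\zeta$ and regular on $\Delta$.
\end{proof}

We normalize $s$ so that the factor in Proposition~\ref{prop:chart} is one.

\subsection{Properness}

Fix $\chi$ and a small neighbourhood $B'$ of $b_0$ in $B$. For $t\in\C$, let
$P_t$ be the space of stable pairs on $X_{t\alpha}$ of Euler characteristic
$\chi$ whose cycle projects into $B'$.

\begin{lemma}\label{lem:proper}
The space $\bigcup_tP_t$ is Hausdorff and proper over $B'\times\C$. After
shrinking $B'$, the map $\iota=p_*$ identifies a neighbourhood of $\gamma$ with
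a closed subset of $B'$, and every cycle on $X_\alpha$ over $B'$ lies in $X'$.
\end{lemma}

\begin{proof}
A pure sheaf on $S$ with cycle $D$ is an $\Ocal_D$-module. So a stable pair
over $D$ lives on the torsor $X_{t\alpha}|_D$. Since $H^0(D,\omega|_D)=0$, the
$\omega$-torsors on the curves $D\in B$ form a universal algebraic family over
the vector bundle with fibres $H^1(D,\omega|_D)$. Our family is its pullback
by a holomorphic map from $B'\times\C$.

Compactify the universal torsor to a $\Pp^1$-bundle. The relative stable-pair
spaces \cite{PT} and relative Chow varieties are projective. The section at
infinity has ample normal bundle $\omega^{-1}$. Hence an effective cycle avoids
it exactly when its intersection number with it is zero. This is a closed
condition, which proves properness for both pairs and cycles. By
Lemma~\ref{lem:present}(i), a cycle on $X_\alpha$ is determined by its image in
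$B'$. A proper injection is a closed topological embedding, and the remaining
assertions follow.
\end{proof}

\section{Orientations}\label{sec:or}

\subsection{The orientation of a presentation}

For sheaves $F,F'$ on $X'$, the sequence \eqref{eq:res} gives a triangle
\begin{equation}\label{eq:triangle}
 p_*\RcHom(F,F')\longrightarrow\RcHom(G,G')
 \xrightarrow{\ [\varphi,\,\cdot\,]\ }\RcHom(G,G'\otimes\omega)\longrightarrow .
\end{equation}
Its Serre dual is the triangle for $(F',F)$. Taking $F'=F$ gives
$\det\RHom(F,F)\cong\det\RHom(G,G)^{2}$. This is an orientation $o_{\nu,y}$ of
the stack of sheaves supported in $X'$.

Some identifications of determinant lines below hold up to signs and powers of
the normalizing constants in Serre duality. Such a ratio is continuous and has
countably many values. It is therefore locally constant, also in families of
presentations. We fix a square root of each value once and for all.

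An orientation $o$ of $\fM$ induces the orientation
$o(F\oplus F')\otimes\det\RHom(F,F')^{-1}$ of $\fM\times\fM$. We call $o$
\emph{additive} if this is isomorphic to $o\boxtimes o$.

\begin{lemma}\label{lem:local-or}\leavevmode
\begin{enumerate}
\item The orientation $o_{\nu,y}$ is canonically additive.
\item For a special presentation, it is canonically the orientation of the
chart $(\fU,W+f)$.
\item For fixed $F$ and $\nu$, it has no monodromy as $y$ varies.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The triangles for $(F,F')$ and $(F',F)$ are dual. They therefore give the
same isomorphism
$\det\RHom(F,F')\cong\det\RHom(G,G')\otimes\det\RHom(G',G)$, and the cross
terms contribute its square.

(ii) The complex $\RHom(G,G)$ is the fibre of
$R\Gamma(\End E)\to R\Gamma(\End E(1))$, and $R\Gamma(\End E(1))$ is computed
by the polar part map on the space of $\theta$. Hence $K_\fU$ restricts to
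$\det\RHom(G,G)$. The Hessian complex of $W+f$ is an extension of
$\RHom(G,G)[1]$ by its shifted dual $\RHom(G,G\otimes\omega)$. Linearizing the
critical equations in Proposition~\ref{prop:chart} shows that the connecting
map is $[\varphi,\cdot\,]$. In degree one it is the obstruction to carrying
$\varphi$ along a deformation of $G$. Thus the long exact sequence agrees with
that of \eqref{eq:triangle} up to this middle map, and in both sequences the
second half is dual to the first. At each point both orientations are the
determinant of this sequence.

(iii) The determinant isomorphism of a triangle is determined by its long
exact sequence of cohomology sheaves. Near a point of $\Pp^2$, write
$G=\bigoplus G_x$ over its preimages $x$ in the support of $F$. Then
\eqref{eq:triangle} is a direct sum over pairs $(x,x')$. On one sheet, two
holomorphic fibre coordinates differ by a form from the base, so the terms
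with $x=x'$ do not depend on $y$. For a double pair, $\RcHom(G_x,G_{x'})$ has
cohomology of finite length, and $[\varphi,\cdot\,]$ is $y(x')-y(x)$ plus a
nilpotent map. The isomorphism therefore depends on $y$ only through
\[
 \prod_{(x,x')}\bigl(y(x')-y(x)\bigr)^{\chi(G_x,G_{x'})}.
\]
The exponent is symmetric in $x$ and $x'$, so this product is a square up to
sign.
\end{proof}

By Lemmas~\ref{lem:present} and~\ref{lem:local-or}(iii), parallel transport in
$y$ glues these orientations. We obtain a square root $o_\nu$ of $K_\fM$ on
the open set $\mathfrak Q\subset\fM\times\mathcal N$ where $\nu$ is adapted to
the support of $F$.

\subsection{The monodromy and its correction}

Let $\Sigma\subset X\times\mathcal N$ be the locus where the $1$-jets of
$\nu_0,\nu_1,\nu_2$ are linearly dependent. It has codimension two and class
$c_2(J^1H)=c_2(X)+6H^2$. All Wu classes of positive degree of a spin
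$6$-manifold vanish, so $c_2(X)\equiv w_4(X)=0$ modulo $2$. We can therefore
choose a $3$-cocycle $\kappa$ on the complement of $\Sigma$, with coefficients
in $\Z/2$, whose image in $H^4_\Sigma(X\times\mathcal N,\Z/2)$ is the class of
$\Sigma$.

Let $\nu$ be adapted to the support $C$ of a cycle $\gamma$. The $2$-cochains
$c$ on $C\times\{\nu\}$ with coboundary $\kappa$, taken modulo coboundaries,
form a torsor under $H^2(C,\Z/2)$. Push it out along evaluation on $[\gamma]$
to obtain a $\Z/2$-torsor $\ell_{\gamma,\nu}$. Such a cochain extends to a
neighbourhood, in which all nearby cycles are homologous to $\gamma$. Hence
$\ell$ is a local system. One cochain $c$ trivializes $\ell$ for all cycles
supported near $C$. Adding a cocycle $c'$ changes this trivialization at
$\gamma'$ by $(-1)^{\langle c',\gamma'\rangle}$.

\begin{proposition}\label{prop:orientation}
The square root $o_\nu\otimes\ell$ descends from $\mathfrak Q$ to an additive
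orientation $o$ of $\fM$.
\end{proposition}

\begin{proof}
The fibres $\mathcal N_C$ of $\mathfrak Q\to\fM$ are connected. It suffices to
show that $o_\nu$ and $\ell$ have the same monodromy on each of them; the
isomorphism of Lemma~\ref{lem:local-or}(i) then descends as well. Both
monodromies are constant in connected families of sheaves supported on $C$,
and both are multiplicative in direct sums. Degenerating $F$ to the associated
graded of a filtration, we may assume that $F$ is the structure sheaf of a
point, or is torsion-free of rank one on an integral curve $C$. For a point,
$\mathcal N\setminus\mathcal N_C$ has codimension two and there is nothing to
prove.

Let $C$ be integral. Cubics separate any four points, and any two $1$-jets.
Triples with a base point on $C$ form a set of codimension two. Triples with
infinitely many double pairs also have codimension at least two: if
$\nu_0,\nu_1$ are not proportional on $C$, the bad $\nu_2$ lie in finitely many
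linear subspaces of codimension at least two. So the only divisor in
$\mathcal N\setminus\mathcal N_C$ is the image of the irreducible variety
$\Sigma\cap(C\times\mathcal N)$. Take a disc $\Lambda$ transverse to this
divisor at a general point $\lambda=0$. Then $p_0$ has exactly one critical
point $x$ on $C$. It is a smooth point of $C$ and lies in no double pair,
$p_0|_C$ is an immersion at $x$, and $C\times\Lambda$ meets $\Sigma$
transversely at $(x,0)$. The monodromy of $\ell$ around $\lambda=0$ is given by
this intersection number, so it is $-1$.

The sheaves $G_\lambda=p_{\lambda*}F$ form a flat family over $\Lambda$. Let
$\mathcal C$ be the cone of the first map of \eqref{eq:triangle} on
$\Pp^2\times\Lambda$. Near the preimages of the singular points of $p_0(C)$,
choose $y_\lambda$ holomorphic and separating for all $\lambda\in\Lambda$.
Elsewhere the choice is irrelevant, by the proof of
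Lemma~\ref{lem:local-or}(iii). We obtain isomorphisms
$\mathcal H^i(\mathcal C)\cong\mathcal Ext^i(G,G\otimes\omega)$ away from the
single point $(p_0(x),0)$.

Near that point, the sheaves $\mathcal Ext^i(F,F)$ and $\mathcal Ext^i(G,G)$ are
the exterior powers of the normal bundles $N$ and $N'$ of the curve in $X$ and
in $\Pp^2$. By transversality, the two components of $N\to N'$ are local
coordinates on the surface $C\times\Lambda$. Hence
$\mathcal H^0(\mathcal C)=\ker(N\to N')$ is a line bundle, and there is an
exact sequence
\[
 0\longrightarrow\C_{(x,0)}\longrightarrow\mathcal H^1(\mathcal C)
 \longrightarrow\wedge^2N\longrightarrow0.
\]
Isomorphisms of line bundles extend across a point of a smooth surface. So the
isomorphism $\det\RHom(F,F)\cong\det\RHom(G_\lambda,G_\lambda)^2$ has order
$\pm1$ at $\lambda=0$, and the monodromy of $o_\nu$ is also $-1$.
\end{proof}

By the Riemann existence theorem $o$ is algebraic. We use it on $M_\beta$ and,
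through Lemma~\ref{lem:pairs}, on $\fW$.

\section{The stable-pair exponential}\label{sec:PT}

Fix $(\chi,\beta)$ and put $d=H\cdot\beta$. Let $\mathcal R$ be the coefficient
of $q^\chi Q^\beta$ in $\ExpChow(\bigoplus\mathcal A_{\beta'}(q)Q^{\beta'})$,
shifted by $[\chi]$. Let $\mathcal R^0$ be the corresponding coefficient for
the plane. Using Proposition~\ref{prop:pure}, fix once and for all an
isomorphism $K^{0,\PT}_{\chi,d}\cong\mathcal R^0$. Fix also a pole order $m$
large enough for all of $P^0_{\chi,d}$ and for all $M^0_{d'}$ with $d'\le d$.

\subsection{The local isomorphism}

\begin{proposition}\label{prop:local}
A special presentation along the support of $\gamma$, together with a cochain
$c$ trivializing $\ell$, determines isomorphisms near $b_0$,
\[
 \iota_*K^\GV_\beta\cong\phi_fK^{0,\GV}_d,\qquad
 \iota_*K^\PT_{\chi,\beta}\cong\phi_fK^{0,\PT}_{\chi,d}.
\]
They commute with $c_1(\mathcal L_k)$.
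\end{proposition}

\begin{proof}
By Lemma~\ref{lem:proper} we may replace $X$ by $X_\alpha$. By
Lemma~\ref{lem:local-or}(ii), $c$ identifies $o$ with the orientation of the
chart.

A sheaf $F$ with $\chi(F)=1$ is stable exactly when $G$ is stable. Indeed, for
the maximal destabilizing subsheaf $G'\subset G$, the map
$G'\to(G/G')\otimes\omega$ induced by $\varphi$ vanishes for slope reasons.
For stable $G$ we have $\Ext^2(G,G)=0$, so the polar part of $\theta$ cuts out
the stack of $M^0_d$ transversely. After a translation of $\xi$, the function
$W+f$ is the sum of $f|_{M^0_d}$ and the pairing of $\xi$ with this polar part.
Hence $(M^0_d,f)$ is an oriented critical chart for $M_\beta$. The first
isomorphism follows because $M^0_d$ is proper over the Chow variety.

Let $\fU'$ be the stack of $(E,\theta,\xi,\sigma)$ with $0\ne\sigma\in H^0(E)$.
It is smooth, since $H^1(\End E)\to H^1(E)$ is onto. On $\fU'$ the last
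critical equation for $W+tf$ becomes $[\theta,\varphi]=\sigma\psi$, with a
Lagrange multiplier $\psi\in H^1(E)^*$. On the open set where $\sigma$
generically generates $E$ under $\theta$ and $\varphi$, one has $\psi=0$
\cite[Chapter~2]{Nakajima}. Thus for small $t$ the space $\bigcup_tP_t$ is open
in the relative critical locus. By Lemma~\ref{lem:pairs}, $(\fU',W+tf)$ is an
oriented chart for $P_t$. At $t=0$ it is the standard chart of the shifted
cotangent stack of surface pairs, with its cotangent orientation \cite{Kinjo}.
So it defines the sheaf of Section~\ref{sec:plane}.

The space $P_0$ is Hausdorff and its points have trivial stabilizers. Local
slices therefore glue along it to a complex manifold $U$, \'etale over $\fU'$,
with $\Crit(W|_U)=P_0$. Its germ along $P_0$ is unique. Apply
Lemma~\ref{lem:deform} to $U\to B^+$, with $\mathbf e$ the Euler field of
$\xi$. By openness and Lemma~\ref{lem:proper}, $Y\cap\Crit(W+tf)=P_t$ for small
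$t$. For $t>0$, scaling $\xi$ identifies the chart of $P_t$ with that of $P_1$,
up to a positive factor in the function. Lemma~\ref{lem:deform} now gives the
second isomorphism.

By the support statement of that lemma, the isomorphism is independent of $Y$.
By the flow of $\mathbf e$ it is independent of $t$. Finally, $\mathcal L_k$
extends to $\det R\Gamma(E(-k))^{-1}$ on $U$ and on $M_d^0$, and all the maps
used commute with cup product.
\end{proof}

The addition maps are finite, and $\iota$ matches the decompositions of
$\gamma$ with those of $b_0$. The function $f$ is additive. So Thom--Sebastiani
and the first isomorphism of Proposition~\ref{prop:local}, applied at all
subcycles of $\gamma$, give $\phi_f\mathcal R^0\cong\iota_*\mathcal R$. We
obtain
\begin{equation}\label{eq:Theta}
 \iota_*K^\PT_{\chi,\beta}\cong\phi_fK^{0,\PT}_{\chi,d}
 \cong\phi_f\mathcal R^0\cong\iota_*\mathcal R .
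\end{equation}
Since $\iota_*$ is exact and fully faithful, this gives isomorphisms
$\Theta^i:{}^pH^iK^\PT_{\chi,\beta}\to{}^pH^i\mathcal R$ near $\gamma$.

\subsection{Gluing}

\begin{proposition}\label{prop:independent}
The germ of $\Theta^i$ at $\gamma$ is independent of the special presentation
and of $c$.
\end{proposition}

\begin{proof}
Changing $c$ by a cocycle $c'$ multiplies the first map of \eqref{eq:Theta} by
$(-1)^{\langle c',\gamma\rangle}$. On the summand of a decomposition
$\gamma=\sum\gamma_j$, it multiplies the last map by
$\prod_j(-1)^{\langle c',\gamma_j\rangle}$. These signs cancel.

By Lemma~\ref{lem:present}(ii), any two special presentations are joined by a
chain of special families. So consider a family over a small ball $\Lambda$
centred at $0$, with one cochain $c$ for the whole family. It gives a
holomorphic function $f(b,\lambda)$, normalized to vanish at
$(p_{\lambda*}\gamma,\lambda)$. It also gives families of charts
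$(U,g_\lambda)$ for one fixed $d$-critical space $Z$. Here either $Z$ is open in
$P_{\chi,\beta}$ and $g_\lambda=W+tf_\lambda$, or $Z$ is open in some
$M_{\beta'}$ and $g_\lambda=f_\lambda$.

Such a family of charts is locally trivial. First change coordinates,
holomorphically in $\lambda$, so that the embedding of $Z$ is constant, with
ideal $J$. By Proposition~\ref{prop:chart}, $g_\lambda-g_0$ then lies in $J^2$,
and it vanishes at $\lambda=0$. The functions $g_0+\tau(g_\lambda-g_0)$,
$0\le\tau\le1$, all have relative Jacobian ideal $J$. Moser's argument gives a
further change of coordinates, equal to the identity on $Z$ and at
$\lambda=0$, that carries $g_\lambda$ to $g_0$. The identifications of $o$ with
the orientations of these charts are parallel in $\lambda$, by the construction
of $o$. Hence, for the function $g$ on $U\times\Lambda$,
\[
 \phi_g\Q_{U\times\Lambda}[\dim U]\cong\Phi\boxtimes\Q_\Lambda ,
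\]
and this restricts at each $\lambda$ to the isomorphism given by the chart
$(U,g_\lambda)$.

Now repeat the construction of \eqref{eq:Theta} over $B^+\times\Lambda$. It uses
only proper direct images, the maps \eqref{eq:zigzag}, the fixed isomorphism
for the plane, and Thom--Sebastiani. All of these commute with the restriction
maps $(\phi_gA)|_\lambda\to\phi_{g_\lambda}(A|_\lambda)$. We obtain an
isomorphism
\[
 {}^pH^iK^\PT_{\chi,\beta}\boxtimes\Q_\Lambda\longrightarrow
 {}^pH^i\mathcal R\boxtimes\Q_\Lambda
\]
whose restriction at $\lambda$ is $\Theta^i_\lambda$. Pullback along a
projection with contractible fibre is fully faithful, so $\Theta^i_\lambda$ is
constant.
\end{proof}

\begin{theorem}[PT/GV]\label{thm:PT}
Relative hard Lefschetz holds for $K^\PT_{\chi,\beta}$ and $K^\GV_\beta$ with
respect to $c_1(\mathcal L_k)$, $k\gg0$. Both complexes split into their
perverse cohomology sheaves, and $K^\PT_{\chi,\beta}\cong\mathcal R$.
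\end{theorem}

\begin{proof}
A special presentation along $\gamma$ is also one along each nearby cycle, and
it gives the same $\Theta^i$ there. By Proposition~\ref{prop:independent} the
local isomorphisms agree on overlaps. Morphisms of perverse sheaves glue, so
${}^pH^iK^\PT_{\chi,\beta}\cong{}^pH^i\mathcal R$ on all of $\Chow_\beta$.

The Lefschetz maps are globally defined. Locally they are obtained from those
of Proposition~\ref{prop:pure} by the exact functor $\phi_f$, so they are
isomorphisms. Deligne's criterion \cite{Deligne} splits $K^\PT_{\chi,\beta}$
and $K^\GV_\beta$. The complex $\mathcal R$ is a sum of shifted perverse
sheaves by \eqref{eq:A}, because the addition maps are finite. The last
assertion follows.
\end{proof}

\section{Hilbert schemes of curves}\label{sec:hilbert}

\subsection{The two stratifications}

For a stack $\mathfrak X$, let
$\operatorname{Grad}\xleftarrow{\mathrm{gr}}\operatorname{Filt}
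\xrightarrow{\mathrm{ev}}\mathfrak X$ be its stacks of graded and filtered
points. At a graded point, let $\mathrm{ind}$ be the dimension of the
attracting part minus that of the repelling part of
$T_x\mathfrak X-\operatorname{Lie}\operatorname{Aut}(x)$.

\begin{theorem}[Kinjo--Park--Safronov \cite{KPS}; see also \cite{Descombes}]
\label{thm:KPS}
Let $\mathfrak X$ be an oriented quasi-separated $d$-critical stack with affine
stabilizers. For the induced $d$-critical structure and orientation on
$\operatorname{Grad}$,
\[
 R\mathrm{gr}_*\,\mathrm{ev}^!\Phi_{\mathfrak X}\cong
 \Phi_{\operatorname{Grad}}[\mathrm{ind}].
\]
\end{theorem}

The induced orientation takes the orientation of an equivariant chart to that
of its fixed locus. Let $\mathfrak T_n\subset\fM$ be the stack of sheaves of
length $n$, and put $\mathcal T_n=H^*(\mathfrak T_n,\Phi)$. This graded vector
space is bounded below and finite-dimensional in each degree. The stack
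$\fW_{\chi,\beta}$ is of finite type. Let $\varpi$ be its map to $\Chow_\beta$.

Consider the graded points $(F_0,\sigma)\oplus T$ with $T\in\mathfrak T_n$ of
weight $\pm1$. They form a component $\fW_{\chi-n,\beta}\times\mathfrak T_n$ of
$\operatorname{Grad}$. The construction of Lemma~\ref{lem:pairs} commutes with
taking fixed loci, and $o$ is additive. Hence the induced orientation is the
product orientation. The index for $\fM$ is $\pm\chi(F_0,T)=0$. Passing to
$\fW$ adds the space $H^0(T)$, so the index for $\fW$ is $\pm n$. The sign is
$+$ for filtrations with subobject $T$, and $-$ for filtrations with quotient
$T$.

\begin{proposition}\label{prop:split}
There are isomorphisms in the derived category of $\Chow_\beta$,
\[
 \bigoplus_{n\ge0}K^\PT_{\chi-n,\beta}\otimes\mathcal T_n[n]
 \ \cong\ R\varpi_*\Phi\ \cong\
 \bigoplus_{n\ge0}K^\DT_{\chi-n,\beta}\otimes\mathcal T_n[-n].
\]
\end{proposition}

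\begin{proof}
For the first isomorphism, stratify $\fW_{\chi,\beta}$ by the length of the
maximal zero-dimensional subsheaf of $F$. For the second, use the length of the
cokernel of $\sigma$. In either case fix $n\ge1$. Let $\fW'$ be the open
substack where the length is at most $n$. Let $i:\mathfrak S\to\fW'$ be the
closed stratum where it equals $n$, and $j$ the inclusion of its complement.
Let $\mathfrak Z$ be $P_{\chi-n,\beta}\times\mathfrak T_n$ in the first case and
$I_{\chi-n,\beta}\times\mathfrak T_n$ in the second.

On $\mathrm{gr}^{-1}(\mathfrak Z)$ the map $\mathrm{ev}$ to $\fW'$ is a relative
Quot scheme, and it is a bijection onto $\mathfrak S$. It is therefore a
universal homeomorphism onto $\mathfrak S$. By Theorem~\ref{thm:KPS}, the
complex $A=R\varpi_*i_*i^!\Phi$ is the $n$-th summand in the statement. It
remains to prove that $A\to R\varpi_*(\Phi|_{\fW'})$ is a split monomorphism.

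Choosing a basis of $H^0(F\otimes H^k)$ for $k\gg0$ gives
$\fW'=[Y/\mathrm{GL}_N]$, with $Y$ quasi-projective and the action linearized.
Let $\T$ be the diagonal torus and $\lambda$ the cocharacter with $n$ weights
$\pm1$ and all others zero. The fixed locus $Z=Y^\lambda$ lies over
$\mathfrak S$. It presents $\mathfrak Z$ as a quotient by the centralizer of
$\lambda$. Let $A_\T$ and $A'_\T$ be the $\T$-equivariant direct images on
$\Chow_\beta$ of $(i^!\Phi)|_Z$ and $\Phi|_Z$. By the contraction principle,
$R\mathrm{gr}_*$ is restriction to $\mathfrak Z$. So $A\to A_\T$ is pullback to
a flag bundle, and it is split. The composite $A\to A_\T\to A'_\T$ factors
through $R\varpi_*(\Phi|_{\fW'})$. It suffices to split $A_\T\to A_\T'$.

The cocharacter $\lambda$ has no fixed point over the complement of
$\mathfrak S$. This part of $Y$ is thus covered by finitely many invariant open
sets, each carrying an invertible function whose $\T$-weight is nontrivial on
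$\lambda$. The product $e\in H^*(B\T)$ of these weights vanishes in its
equivariant cohomology. Hence $e$ acts by zero on $Rj_*j^*\Phi$, and so on the
cone of $A_\T\to A'_\T$. It follows that multiplication by $e$ on $A_\T$ factors
through $A'_\T$.

Write $\T=\T'\times\lambda(\C^*)$, so that $[Z/\T]=[Z/\T']\times B\C^*$. By
Theorem~\ref{thm:KPS}, $(i^!\Phi)|_Z$ is a shifted perverse sheaf. It is
therefore pulled back from the first factor, and $A_\T=A_{\T'}\otimes\Q[u]$
with $u$ of degree two. Up to a scalar, $e$ is a monic polynomial in $u$ with
coefficients in $H^*(B\T')$. By division with remainder, multiplication by $e$
and the inclusion of $\bigoplus_{l<\deg_ue}A_{\T'}u^l$ together give an
isomorphism onto $A_\T$. So $e$ is a split monomorphism, and hence so is
$A_\T\to A'_\T$.
\end{proof}

\subsection{The cohomological DT/PT correspondence}

\begin{theorem}[DT/PT]\label{thm:DTPT}
For all $(\chi,\beta)$ there is an isomorphism in $D^b_c(\Chow_\beta,\Q)$,
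\[
 K^\DT_{\chi,\beta}\cong\bigoplus_{n\ge0}
 H^*(\Hilb^nX,\Phi)\otimes K^\PT_{\chi-n,\beta}.
\]
\end{theorem}

\begin{proof}
The category $D^b_c(\Chow_\beta,\Q)$ is idempotent complete with
finite-dimensional morphism spaces, so it is Krull--Schmidt. The sums in
Proposition~\ref{prop:split} have finitely many terms below any given degree.
The multiplicity of an indecomposable object in them is therefore finite and
well defined.

Fix an indecomposable $L$. Let $m_\DT(q,y)$ and $m_\PT(q,y)$ be the series in
which the coefficient of $q^\chi y^k$ is the multiplicity of $L[-k]$ in
$K^\DT_{\chi,\beta}$ and in $K^\PT_{\chi,\beta}$. Let $\tau(q)$ and $z_0(q)$ be
the generating series of the Poincar\'e series in $y$ of $\mathcal T_n$ and of
$H^*(\Hilb^nX,\Phi)$. Proposition~\ref{prop:split}, for the class $\beta$ and
for the class $0$, gives
\[
 m_\PT\,\tau(q/y)=m_\DT\,\tau(qy),\qquad \tau(q/y)=z_0(q)\,\tau(qy).
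\]
Since $\tau$ has constant term one, $m_\DT=z_0\,m_\PT$. Thus every
indecomposable object has the same multiplicity on the two sides of the
asserted isomorphism.
\end{proof}

\end{document}
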